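\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{parraf}[thm]{}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{thm}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FX}{\mathfrak X}
\newcommand{\FY}{\mathfrak Y}
\newcommand{\CO}{\mathcal O}
\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CL}{\mathcal L}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
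\DeclareMathOperator{\Num}{Num}

\begin{document}

\title[Rational functions on smooth formal schemes]{Rational functions on smooth formal schemes with ample normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth formal scheme is locally the completion of a smooth variety, but globally it may have no rational functions besides the constants. We study smooth formal schemes whose reduced subscheme is a complex projective manifold with ample normal bundle. Our main result is that, in codimension two and large dimension, the field of formal rational functions always has maximal transcendence degree. The same holds in any codimension, for large dimension, if the normal bundle extends to the formal scheme or is filtered by line bundles. In these cases this answers the formal version of a question of Falla Luza, Loray and Pereira. The proof uses a numerical criterion for ampleness on complete intersections, which we deduce from Faltings' product theorem.
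\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Formal schemes usually enter algebraic geometry as completions of varieties, and it is natural to ask how far an abstract smooth formal scheme can be from one of these. Locally there is no difference. Alonso, Jerem\'{\i}as and P\'erez proved that a smooth morphism of locally noetherian formal schemes is locally \'etale over an affine space, and locally a completion of a smooth adic morphism \cite[Proposition 5.9, Theorem 7.13]{AJP}. Globally, the first test is the field $K(\FY)$ of formal rational functions of Hironaka and Matsumura \cite{HM}. If $\FY$ is a completion of a smooth variety, the transcendence degree of this field is at least $\dim\FY$.

Suppose that the reduced subscheme of $\FY$ is a complex projective manifold $Y$, of dimension $d\geq1$ and codimension $c$, with ample normal bundle. Hartshorne showed that the transcendence degree of $K(\FY)$ is at most $d+c$ \cite{Ha}. Griffiths \cite{Gr} and Gieseker \cite{Gi} studied to what extent embeddings with positive normal bundle are determined by their infinitesimal neighborhoods. The existence of functions is less well understood. If $c=1$ and $d\geq2$ the neighborhood is algebraic; for germs of complex manifolds this is a theorem of Rossi \cite{Ro}. If $c\geq d$, Falla Luza, Loray and Pereira showed that every transcendence degree between $0$ and $d+c$ occurs, for germs and for their formal completions \cite[Theorem A and \S3.2]{FLP}. They asked whether the transcendence degree of a germ must be maximal when $c<d$ \cite[Question 1.1]{FLP}. We know of no answer in the literature for any $c\geq2$, however large $d$ is.

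We settle the formal question in codimension two for large dimension. \emph{There is an absolute constant $d_0$ such that, if $c=2$, $d\geq d_0$ and the normal bundle is ample, then $K(\FY)$ is finitely generated of transcendence degree $d+2$} (Theorem \ref{codimtwo}). Nothing else is assumed about $Y$, its normal bundle or $\FY$; in particular, no line bundle on $\FY$ is given in advance. For arbitrary $c$ and $d\geq d_0(c)$, we obtain the same conclusion when the normal bundle has a filtration whose quotients of rank at least two extend to $\FY$ (Theorem \ref{main}). This includes zero schemes of sections of vector bundles, split normal bundles, and formal schemes that retract onto $Y$. In all these cases $\FY$ has a generically \'etale rational map to affine space, which is a global, birational counterpart of the local structure theorem. We do not reach the whole range $c<d$, and we do not discuss convergence.

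The main difficulty is to choose the line bundle whose sections will give the functions. For $c=1$ one takes $\CO(Y)$. For $c\geq2$ there is no obvious candidate, and ampleness on $Y$ is not enough. For instance, let $Y\subset\PP^1\times B$ be a smooth ample divisor that is finite over $B$, and let $A$ be sufficiently ample on $B$. Then $\CO(-1)\boxtimes A$ is ample on $Y$, but its positive powers have no sections on the completion along $Y$.

After the preliminaries, the paper has three parts. The first, Sections \ref{sec2} and \ref{sec3}, constructs chains of hypersurfaces in the flag bundle of the normal bundle along which the Chern roots become ample one after another. It rests on a numerical criterion for ampleness on complete intersections (Theorem \ref{nakai}), proved by the method of Vojta and Faltings \cite{Fa}. Similar numerical conditions appear in the work of Chen, Nie and Xu on Hessian equations \cite{CNX}, which we do not use.

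The second part, Sections \ref{sec4} and \ref{sec5}, selects the line bundle and counts its sections. We adjust the chain so that all the relevant classes are almost proportional on the surface at its end. They may still be far from proportional on some divisors, and we correct for all these divisors at once (Proposition \ref{class}). The variance estimate behind this correction is akin to the local-to-global arguments for log-concave polynomials in \cite{ALOV}. The count itself (Theorem \ref{growth}) is an algebraic Morse inequality, in the spirit of Demailly \cite{De} and of Marinescu's version for pseudoconcave manifolds \cite{Ma}. The third part, Section \ref{sec6}, passes from sections to functions and contains the main theorems.

\section{Preliminaries}\label{sec1}

We work over $\CC$. Varieties are irreducible. Line bundles on varieties are written additively, $\Num(X)$ is the real vector space of numerical divisor classes, and $a_+=\max(a,0)$.

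\begin{parraf}\label{thick}
Let $X$ be a smooth projective variety of dimension $n\geq1$. A \emph{smooth thickening} of $X$ is a noetherian formal scheme $\FX$, smooth over $\CC$ in the sense of \cite{AJP}, whose reduced subscheme is $X$. Let $\CI$ be the ideal of $X$. The \emph{normal bundle} is $N=(\CI/\CI^2)^\vee$, and its rank $c\geq 1$ is the \emph{codimension}. The ideal $\CI$ is locally generated by a regular sequence, $\CI^m/\CI^{m+1}=S^mN^\vee$, and $\dim\FX=n+c$.

The global sections of the sheaf of total quotient rings form a field $K(\FX)$ \cite{HM}. If $N$ is ample, its transcendence degree is at most $n+c$, and it is finitely generated when equality holds \cite[Theorem 6.7]{Ha}.
\end{parraf}

\begin{parraf}\label{facts}
Besides Kodaira vanishing and the Hodge index theorem, we use the following facts.
\begin{enumerate}
\item Ampleness is an open condition in proper families \cite[1.2.17, 6.1.9]{La}.
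\item If $P,P'$ are nef classes on a projective variety of dimension $j$, then $\vol(P-P')\geq P^j-jP^{j-1}P'$ \cite[2.2.15]{La}.
\item A nef $\QQ$-twisted vector bundle on a projective variety of dimension $j$ has $c_j\geq0$ \cite[8.2.1]{La}.
\item If $X$ is smooth projective of dimension at least $3$, $A$ is ample, $a\gg0$ and $X'\in|aA|$ is very general, then $\Pic X\cong\Pic X'$ and $\Num(X)\cong\Num(X')$. These are the Lefschetz theorems; see \cite{RS} for dimension $3$.
\item On a very general product of principally polarized abelian varieties, every Hodge class is a polynomial in the polarizations of the factors. Indeed, such a class is fixed by a finite index subgroup of the monodromy group, hence by a product of symplectic groups.
\end{enumerate}
\end{parraf}

\begin{parraf}\label{product}
Let $P\neq0$ be a form of bidegree $(d_1,d_2)$ on $\PP^b\times\PP^{b'}$, over an algebraically closed field of characteristic zero. Its \emph{index} at a point is the least value of $i_1/d_1+i_2/d_2$ for which some partial derivative of order $(i_1,i_2)$ is nonzero there. We need the following case of the product theorem \cite[\S3]{Fa}, \cite{Ev}.

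\emph{Given $b,b'\geq1$ and $\epsilon>0$, there is a constant $C$ such that, if $d_1/d_2\geq C$, each irreducible component of the locus of index at least $\epsilon$ lies in a product $Z_1\times Z_2\neq\PP^b\times\PP^{b'}$ of subvarieties of degree at most $C$.}
\end{parraf}

\begin{parraf}\label{restr}
Put $\chi_1=h^0-h^1$. For an exact sequence $0\to G'\to G\to G''\to0$ of coherent sheaves on a proper scheme, the long exact sequence gives $\chi_1(G)\geq\chi_1(G')+\chi_1(G'')$.

Let $X=X_0\supset\dots\supset X_r$ be smooth projective varieties with $\dim X_r\geq2$. Suppose that $X_j$ is an ample divisor of $X_{j-1}$, cut out by a section of the restriction of a line bundle $H_j$ on $X$. For any line bundle $G$ on $X$ we have
\begin{align}
h^i(X,G)&\leq\sum_{s\in\NN^r}h^i\Bigl(X_r,G-\sum s_jH_j\Bigr)\qquad(i<\dim X_r),\label{upper}\\
\chi_1(X,G)&\geq\sum_{s\in\NN^r}\chi_1\Bigl(X_r,G-\sum s_jH_j\Bigr),\label{lower}
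\end{align}
and the sums have finitely many nonzero terms. For $r=1$, filter $G$ by the subsheaves $G-sH_1$, whose cohomology below the top degree vanishes for $s\gg0$. The general case follows by induction.
\end{parraf}

\section{Ampleness on complete intersections}\label{sec2}

\begin{thm}\label{nakai}
Let $Z$ be a projective variety, $\varphi\colon Z\to\PP^r$ a morphism, $A=\varphi^*\CO(1)$, $M$ a line bundle on $Z$ and $k\geq1$. Suppose that
\[M^j\cdot A^k\cdot B>0\]
for every subvariety $B\subset Z$ of dimension $k+j>k$ with $\dim\varphi(B)\geq k$. Then there are hypersurfaces $D_1,\dots,D_k\subset\PP^r$ such that $M$ is ample on $\varphi^{-1}(D_1\cap\dots\cap D_k)$.
\end{thm}

\begin{proof}
We may assume $r>\dim Z$: embed $\PP^r$ linearly in a larger space and use \ref{facts}(1) to make the resulting hypersurfaces general. Let $G=G_1\times\dots\times G_k$ be as in \ref{facts}(5), with $\dim G_i=r$, and put $g=\dim G$. On $G_i$ choose a symmetric very ample multiple $\Theta_i$ of the polarization, a prime divisor $\Lambda_i$, and a finite map $q_i\colon G_i\to\PP^r$ with $q_i^*\CO(1)=\Theta_i$. Put $\Theta=\sum\Theta_i$ and $\Lambda=\prod\Lambda_i$.

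Let $Z'$ be the reduced fiber product of $Z$ and $G$ over $(\PP^r)^k$, with projection $z\colon Z'\to G$. It is finite over $Z$, and $z^*\Theta_i=A$. Fix a very ample $H$ on $Z'$ such that $H+2M$, $H-M$ and $H-z^*\Theta$ are very ample. Degrees are measured by $H$ and $\Theta$. Let $k_0\subset\CC$ be a countable algebraically closed field of definition for these data, and let $t=(t_i)\in G(\CC)$ be generic over $k_0$. For an integer $a>0$ set
\[Z_a=\{x\in Z' : az(x)+t\in\Lambda\}.\]
Its image in $Z$ is $\varphi^{-1}(\bigcap D_i)$, where $D_i=q_i(\{y:ay+t_i\in\Lambda_i\})$. So it suffices to show that $M$ is ample on $Z_a$ for large $a$.

Suppose that it is not. There is $s\in[0,1]$, depending on $a$, such that $M+sH$ is nef but not ample on $Z_a$. Hence, for every $\eta>0$, some irreducible curve $\Gamma\subset Z_a$ satisfies
\begin{equation}\label{small}
(M+sH)\cdot\Gamma<\eta\,H\cdot\Gamma.
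\end{equation}
We regard $\Gamma$ as a curve in $Z'\times\Lambda$ by means of $x\mapsto(x,az(x)+t)$.

\smallskip
\emph{Claim. For each $D$ there are $D'$, $a_0$ and $\eta>0$ with the following property. Let $a\geq a_0$, let $\Gamma$ satisfy \eqref{small}, and suppose $\Gamma\subset B\times C$, where $B\subset Z'$ and $C\subset\Lambda$ are subvarieties defined over $k_0$ of degree at most $D$. Then $\Gamma$ lies in a strictly smaller product of subvarieties defined over $k_0$ of degree at most $D'$.}
\smallskip

Start with a component of $Z'\times\Lambda$ containing $\Gamma$ and apply the Claim $\dim Z+g$ times. Only finitely many degree bounds occur, and they are known beforehand, so we may choose first $a$ and then $\Gamma$ to suit all of them. The dimension drops each time, which is absurd. It remains to prove the Claim. The implied constants below depend on $D$ and the fixed data, but not on $a$ or $s$.

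\emph{Step 1: the generic fiber.} Define $\tau\colon B\times C\to G$ by $\tau(x,y)=y-az(x)$. Its image contains $t$, so it is surjective. The fiber $F=\tau^{-1}(t)$ is reduced and embeds in $B\cap Z_a$. It has pure dimension $j=\dim B-l\geq1$, where $l=g-\dim C\geq k$. Since $t$ is generic,
\[[F]=a^{2l}\,z^*[C]\cdot[B]=\lambda a^{2l}A^l\cdot[B].\]
The second equality uses \ref{facts}(5). The number $\lambda$ is positive and belongs to a finite set depending on $D$. The hypothesis, applied to the images in $Z$ of the cycles $H^{j-i}A^{l-k}B$, gives $M^iH^{j-i}A^lB\geq0$ for all $i$, and $M^jA^lB\geq1$. Therefore
\[(M+sH)^j\cdot F\gg a^{2l},\qquad H^j\cdot F\ll a^{2l}.\]
Fix a small $\eta=\eta(D)\leq1/6$ and a rational number $s'\in[s-3\eta,s-2\eta]$, and put $M'=M+s'H$. By \ref{facts}(2), applied to the components of $F$, and by \eqref{small},
\begin{equation}\label{two}
\vol_F(M')\gg a^{2l},\qquad M'\cdot\Gamma<-\eta\,H\cdot\Gamma.
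\end{equation}

\emph{Step 2: a section.} Put $h=\tau^*\Theta$ and $h'=(y+az)^*\Theta$. These are nef on $B\times C$. If $\Theta_y$ denotes the pull-back of $\Theta$ from $C$, then
\begin{equation}\label{parall}
h+h'=2a^2z^*\Theta+2\Theta_y.
\end{equation}
Let $\delta=K/a^2$, where $K$ is a large integer. For $u=0,1,2$ and $m$ large and divisible, let $\CG_u=\tau_*\CO(m(M'+uH))$. This is a torsion-free sheaf of rank $r_u=h^0(F,m(M'+uH))$. Write $v_u=h^0(G,\CG_u(m\delta\Theta))$ and $\beta=h^0(G,m\delta\Theta)$.

The Koszul complex of two general sections of $mH$ gives an exact sequence $0\to\CG_0\to\CG_1^{\oplus2}\to\CG_2$. Let $\CJ\subset\CG_2$ be the image. As $M'+2H$ is ample on $B$, Serre vanishing shows that $\CG_2$ is generically generated by global sections. So $\CG_2$ contains $\CJ\oplus\CO^{\,r_2-2r_1+r_0}$, and
\begin{equation}\label{count}
v_0\geq2v_1-v_2+(r_2-2r_1+r_0)\beta.
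\end{equation}
For $u=1,2$ the class $P=M'+uH$ is ample on $B$, so $v_u$ is asymptotic to $m^{j+g}(P+\delta h)^{j+g}/(j+g)!$. In the binomial expansion the powers $h^i$ with $i>g$ vanish, and the term containing $h^g$ is asymptotic to $r_u\beta$. By \eqref{parall}, the other terms satisfy
\[\delta^{g-i}P^{j+i}h^{g-i}\ll\delta^{g-i}H^{j+i}(a^2H+\Theta_y)^{g-i}\ll K^{-i}\delta^ga^{2l}\qquad(i\geq1).\]
Thus $v_u=r_u\beta+O(K^{-1}m^ja^{2l}\beta)$ for $u=1,2$, while $r_0\gg m^ja^{2l}$ by \eqref{two}. For $K=K(D)$ large, \eqref{count} gives $v_0>0$. We obtain a nonzero section $\sigma$ of $m(M'+\delta h)$ on $B\times C$, which we take defined over $k_0$.

\emph{Step 3: vanishing along $\Gamma$.} Choose finite surjective linear projections $B\to\PP^b$ and $C\to\PP^{b'}$ over $k_0$. Here $b,b'\geq1$, because $j\geq1$ and $g>\dim Z$. There are $e\ll1$ and nonzero sections $w$ of $eH$ on $B$ and $w'$ of $e\Theta$ on $C$ that annihilate $\Omega_{B/\PP^b}$ and $\Omega_{C/\PP^{b'}}$. To get them, multiply the derivatives of the minimal polynomials of the remaining coordinates. If $w$ or $w'$ vanishes on $\Gamma$, the Claim holds. Otherwise both projections are \'etale at the generic point of $\Gamma$.

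Take affine coordinates on $\PP^b$ and $\PP^{b'}$ near the image of that point. The coordinate derivations $\partial$ and $\partial'$ are global vector fields on these projective spaces. Hence $w\partial$ and $w'\partial'$ are regular derivations on $B\times C$, with values in $eH$ and $e\Theta_y$. Take a partial derivative of $\sigma$ that does not vanish on $\Gamma$ and whose multi-index is minimal with this property, and let $(i_1,i_2)$ be its order. All lower derivatives vanish on $\Gamma$. So the corresponding product of twisted derivations gives a well-defined nonzero regular section of $m(M'+\delta h)+i_1eH+i_2e\Theta_y$ on $\Gamma$. Now $h\cdot\Gamma=0$ and $\Theta_y\cdot\Gamma\leq a^2H\cdot\Gamma$. Taking degrees and using \eqref{two}, we get
\begin{equation}\label{index}
i_1+a^2i_2\geq\eta m/e.
\end{equation}

\emph{Step 4: the product theorem.} By \eqref{parall}, we can multiply $\sigma$ by a nonzero section to obtain a section of $m((2+2K)H+2\delta\Theta_y)$. Its norm to $\PP^b\times\PP^{b'}$ is a nonzero form over $k_0$ of bidegree $\nu m(2+2K,\,2K/a^2)$, with $\nu\leq D^2$. At a smooth point of $B\times C$ the norm is divisible by $\sigma$. By \eqref{index}, its index along the image of $\Gamma$ is therefore at least some $\epsilon(D)>0$. The ratio of the two degrees exceeds $a^2$. For $a$ large, \ref{product} places one of the two projections of $\Gamma$ in a hypersurface of bounded degree defined over $k_0$. Replace $B$ or $C$ by the appropriate component of the preimage of that hypersurface. This proves the Claim.
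\end{proof}

A subbundle of an ample bundle need not be ample. The next result says that one of corank one becomes ample after cutting down about half of the dimension.

\begin{cor}\label{kernel}
Let $0\to S'\to S\to x\to0$ be an exact sequence of vector bundles on a projective variety $F$, where $S$ is ample of rank $r\geq2$ and $x$ is a line bundle. If $k\geq1$ and $2k\geq\dim F+r-2$, then $S'$ is ample on the common zero set of some $k$ sections of positive multiples of $x$.
\end{cor}

\begin{proof}
Apply Theorem \ref{nakai} to the bundle $Z=\PP(S')$ of rank one quotients, with $M=\CO(1)$ and $\varphi$ given by a very ample multiple of $x$. We check its hypothesis. The pull-back of $S$ has a quotient $E$ which is an extension of $x$ by $M$. For a small rational $\epsilon>0$, the twist $E\langle-\epsilon x\rangle$ is nef.

Let $B\subset Z$ have dimension $k+j$, so that $j\leq k$. For $0\leq i\leq j$, apply \ref{facts}(3) to the same twist of $E^{\oplus i}\oplus x^{\oplus(k+j-2i)}$. This gives
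\[(M-\epsilon x)^i\cdot x^{k+j-i}\cdot B\geq0.\]
Suppose that the image of $B$ in $F$ has dimension at least $k$. Then the dimension $i$ of the general fiber is at most $j$, and for this $i$ the inequality is strict. Expanding $M^j=((M-\epsilon x)+\epsilon x)^j$, we obtain $M^jx^kB>0$.
\end{proof}

\section{Chains of hypersurfaces}\label{sec3}

\begin{parraf}\label{setup}
In Sections \ref{sec3}--\ref{sec5} we fix $c\geq1$ and consider the following data:
\begin{enumerate}
\item a smooth projective variety $X$ of dimension $n$;
\item a vector bundle $N$ with a filtration $N=S_1\supset\dots\supset S_{c+1}=0$ whose quotients $x_i=S_i/S_{i+1}$ are line bundles;
\item an ample line bundle $x_0$ such that $N$ is ample on the common zero set of at most $n/2$ sections of positive multiples of $x_0$.
\end{enumerate}
We assume that $n$ is large in terms of $c$. The letter $C$ denotes positive constants that depend only on $c$. The symbol $o(1)$ denotes a quantity bounded by a function of $c$ and $n$ that tends to $0$ as $n\to\infty$.
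\end{parraf}

\begin{parraf}\label{param}
Put $n_c=2$ and $k_c=0$. For $i=c,\dots,1$ define successively
\[k_i=n_i+c\ \ (\text{if }i<c),\qquad \eta_i=\frac1{k_i+\lceil\log n\rceil},\qquad e_i=\eta_i^{-8},\qquad n_{i-1}=n_i+k_i+e_i.\]
Then $\eta_1\leq\dots\leq\eta_c\leq1/\log n$ and $n_0\leq(\log n)^C$. In particular $e_0:=n-n_0$ is at least $n/2$.
\end{parraf}

\begin{defn}
A sequence $A_1,\dots,A_{n-2}$ of $\QQ$-line bundles is \emph{admissible} if it consists of consecutive stages $0,1,\dots,c$ of the following form. Stage $0$ is $e_0$ copies of $x_0$. Stage $i\geq1$ is $e_i$ nonzero nonnegative rational combinations of $x_0,\dots,x_i$, followed by $k_i$ copies of $x_i$.
\end{defn}

\begin{propo}\label{chain}
For each admissible sequence there is a chain of smooth varieties
\[X=X_0\supset X_1\supset\dots\supset X_{n-2}=\Sigma\]
such that $A_j$ is ample on $X_{j-1}$ and $X_j\in|a_jA_j|$. At each step one may take any sufficiently divisible $a_j$ and any general member. The classes $x_0,\dots,x_i$ are ample on $X_{n-n_{i-1}}$, the variety at which stage $i$ begins.
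\end{propo}

\begin{proof}
Suppose that a bundle is ample on the common zeros of sections $f_1,\dots,f_l$ of multiples of an ample class $A$. By \ref{facts}(1), this remains true when $f_1$ is replaced by a general section of $aA$, for any sufficiently divisible $a$. Repeating this, we find that the bundle is ample after $l$ successive general cuts.

Thus $S_1$ is ample after stage $0$. Suppose that $S_i$ is ample at the beginning of stage $i$. Then so is its quotient $x_i$, and hence so are all the classes of that stage. After its first $e_i$ cuts the dimension is $n_i+k_i$. If $i<c$, Corollary \ref{kernel} applies with $k=k_i$, and $S_{i+1}$ is ample at the end of the stage.
\end{proof}

\begin{parraf}\label{form}
To an admissible sequence we attach the bilinear form
\[\ip{M}{M'}=M\cdot M'\cdot A_1\cdots A_{n-2}\]
on $\Num(X)$. We take all $X_j$ very general and of large degree, and identify the spaces $\Num(X_j)$ by \ref{facts}(4). The form is a positive multiple of the intersection form of $\Sigma$. So it is nondegenerate, with exactly one positive eigenvalue. Let $\CP$ be the component of $\{M:\ip MM>0\}$ that contains the ample classes. It contains $x_0,\dots,x_c$.

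The chain can be continued so as to meet any given subvariety of $X_j$ properly. It follows that $A_{j+1}\cdots A_{n-2}$ is nonnegative on effective cycles of codimension two in $X_j$. It also follows that $\ip{x_i}{D}>0$ for every $i$ and every nonzero effective divisor $D$ on $X_j$.
\end{parraf}

The surface $\Sigma$ has many curves that do not come from divisors of $X$. The next result allows us to disregard them. The vector fields in its proof are those used by Voisin in \cite{Vo}.

\begin{propo}\label{descend}
Fix an admissible sequence. Let $\mathcal C\subset\CP$ be a compact set such that $\ip MD\geq0$ for all $M\in\mathcal C$ and all effective divisors $D$ on $X$. Then the chain can be chosen so that every $M\in\mathcal C$ is nef on $\Sigma$.
\end{propo}

\begin{proof}
Assume the inequality for the effective divisors of $W=X_{j-1}$. Let $H$ be a very ample multiple of $A_j$ on $W$. We prove the inequality on $W_t\in|aH|$, for $a$ large and divisible. Here $t$ is generic over a countable algebraically closed field $k_0$ over which $W$, $H$ and generators of $\Num(W)$ are defined.

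Suppose that a prime divisor $D\subset W_t$ has $\ip MD<0$ for some $M\in\mathcal C$. As $\ip HD>0$, the class $D$ is orthogonal to a point of the segment $[H,M]$. These segments fill a compact subset of $\CP$. So, for a fixed norm on $\Num(W)$,
\begin{equation}\label{neg}
-\ip DD\geq\epsilon|D|^2,
\end{equation}
with $\epsilon>0$ independent of $a$. Distinct prime divisors pair nonnegatively by \ref{form}, so $D$ is the only effective divisor in its numerical class. It is therefore defined over $k_0(t)$. Hence it is the generic fiber of a prime divisor $\mathcal D$ in the universal hypersurface $\mathcal W\subset W\times|aH|$. If $\mathcal D$ did not dominate $W$, then $D$ would be the restriction of an effective divisor of $W$, contrary to our assumption. So $\mathcal D\to W$ is generically smooth.

The map $\mathcal W\to W$ is the bundle of lines in $V=\ker(H^0(aH)\otimes\CO_W\to\CO(aH))$. For large $a$, the bundle $V(H)$ is generated by the sections $fu\otimes v-fv\otimes u$, where $u,v\in H^0(H)$ and $f\in H^0((a-1)H)$. By the Euler sequence, $T_{\mathcal W/W}(H)$ is globally generated on $W_t$. Its map to the normal bundle of $\mathcal D$, twisted by $H$, is generically surjective along $D$. Thus $\CO_D(D+H)$ has a nonzero section, and $\ip{D+H}{D}\geq0$ by \ref{form}.

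Together with \eqref{neg}, this confines the class of $D$ to a finite set independent of $a$. Let $D'$ be the line bundle on $W$ that restricts to $\CO(D)$. For $a$ large, $aH-D'$ is ample, so $H^1(W,D'-aH)=0$. Then $D$ extends to an effective divisor on $W$, a contradiction.
\end{proof}

\section{A divisor class adapted to the normal bundle}\label{sec4}

We begin with a consequence of the Hodge index theorem. For a bilinear form and a vector $L$ with $\ip LL>0$, write
\[\|\Gamma\|_L^2=2\ip\Gamma L^2/\ip LL-\ip\Gamma\Gamma.\]

\begin{lem}\label{mart}
Let $T$ be a symmetric $e$-linear form on a real vector space, with $e\geq4$, and let $L=u+w$ satisfy $T(L^e)=1$. Assume that $T(u^aw^b)>0$ for $a+b=e$. Assume also that, for $a+b\leq e-2$, the quadratic form $T(\Gamma^2u^aw^bL^{e-2-a-b})$ has exactly one positive eigenvalue. Put $\ip\Gamma{\Gamma'}=T(\Gamma\Gamma'L^{e-2})$, $\theta=\ip wL$, $\xi=w/\theta$ and $m=\lfloor e/2\rfloor$. Then:
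\begin{enumerate}
\item $\|\xi-L\|_L^2\leq1/(\theta(e-1))$.
\item For $0<\eta\leq1$ there is a linear functional $\rho$ with
\[|\rho(\Gamma)|\leq2\theta^{-1}\exp(-\eta^2m\theta/6)\,\|\Gamma\|_L\]
for all $\Gamma$, and such that
\[\bigl(|\ip{\xi-L}\Gamma|-\eta\ip L\Gamma\bigr)_+\leq\rho(\Gamma)\]
whenever $T(\Gamma u^aw^{m-a}L^{e-1-m})\geq0$ for $0\leq a\leq m$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a random word of length $e$ in the letters $u,w$, the probability of a word being the value of $T$ on it. An initial segment $\omega$ of length $i$ has probability $v_\omega=T(\omega L^{e-i})$. For $i\leq e-2$ put $\ip\Gamma{\Gamma'}_\omega=T(\Gamma\Gamma'\omega L^{e-2-i})/v_\omega$. This form satisfies $\ip LL_\omega=1$ and is negative semidefinite on $L^\perp$.

Given $\omega$, the next letter is $w$ with probability $\theta_\omega=\ip wL_\omega$. The number of letters $w$ among the remaining $e'=e-i$ has variance
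\[e'\theta_\omega(1-\theta_\omega)+e'(e'-1)(\ip ww_\omega-\theta_\omega^2).\]
Since a variance is nonnegative,
\begin{equation}\label{pinch}
-\ip{w-\theta_\omega L}{w-\theta_\omega L}_\omega\leq\frac{\theta_\omega(1-\theta_\omega)}{e-i-1}.
\end{equation}
For $i=0$ this gives (1).

Fix $\Gamma$. Let $r_i=\ip\Gamma L_\omega$ and $q_i=\ip\Gamma\Gamma_\omega$, where $\omega$ is the initial segment of length $i$. Both sequences are martingales, and $\nu_i=r_i^2-q_i\geq0$. Given $\omega$, put $b=\ip{\Gamma-r_iL}{w-\theta_\omega L}_\omega$. The increment $r_{i+1}-r_i$ equals $b/\theta_\omega$ or $-b/(1-\theta_\omega)$, according as the next letter is $w$ or $u$. By Cauchy--Schwarz on $L^\perp$ and \eqref{pinch}, its conditional variance is
\[\frac{b^2}{\theta_\omega(1-\theta_\omega)}\leq\frac{\nu_i}{e-i-1}.\]
Hence $\EE\nu_{i+1}\leq\frac{e-i}{e-i-1}\EE\nu_i$, and so $\EE\nu_m\leq2\nu_0$. It follows that
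\begin{equation}\label{ltwo}
\EE r_m^2\leq q_0+2\nu_0=\|\Gamma\|_L^2.
\end{equation}

Let $J$ be the number of letters $w$ among the first $m$. The hypothesis on eigenvalues makes the sequences $T(w^jL^{e-j})$ and $T(u^jL^{e-j})$ log-concave. They are therefore bounded by $\theta^j$ and $(1-\theta)^j$. So, for $z\geq0$, the expectations of $(1+z)^J$ and $(1+z)^{m-J}$ are at most their values for the binomial law. The usual Chernoff bound follows:
\[\Pr(|J-m\theta|\geq\eta m\theta)\leq2\exp(-\eta^2m\theta/3).\]
Define
\[\rho(\Gamma)=\EE\Bigl[r_m\bigl(|J/(m\theta)-1|-\eta\bigr)_+\Bigr].\]
The second factor is at most $1/\theta$, so the first inequality of (2) follows from \eqref{ltwo} and Cauchy--Schwarz. By symmetry, $\ip L\Gamma=\EE r_m$ and $\ip\xi\Gamma=\EE[r_mJ/(m\theta)]$. This gives the second inequality when $r_m\geq0$.
\end{proof}

\begin{parraf}\label{choice}
We now select one admissible sequence. For $t\in[0,1]^c$ put
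\[L_0=x_0,\qquad L_i=(1-t_i)L_{i-1}+t_ix_i,\]
and let the first $e_i$ classes of stage $i$ all be $L_i$. The resulting form depends polynomially on $t$. Expanding it into forms of admissible sequences, we see that all $\ip{x_a}{x_b}$ are positive. So the functions
\[\theta_i(t)=\ip{t_ix_i}{L_i}/\ip{L_i}{L_i}\]
are continuous on the cube. Moreover $\theta_i=0$ for $t_i=0$ and $\theta_i=1$ for $t_i=1$. By the Poincar\'e--Miranda theorem and continuity, there is a rational $t$ such that
\[\eta_i^4\leq\theta_i\leq2\eta_i^4\qquad(1\leq i\leq c).\]
We fix this $t$, and with it the sequence and the form.

Let $\ell_0$ be the positive multiple of $x_0$ with $\ip{\ell_0}{\ell_0}=1$, and write $\|\cdot\|=\|\cdot\|_{\ell_0}$. Let $\ell_i$ and $\xi_i$ be the positive multiples of $L_i$ and $x_i$ for which
\begin{equation}\label{convex}
\ell_i=(1-\theta_i)\ell_{i-1}+\theta_i\xi_i
\end{equation}
is, term by term, a multiple of the equation defining $L_i$.
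\end{parraf}

\begin{lem}\label{estimates}
For $1\leq i\leq c$ we have $\|\xi_i-\ell_i\|\leq C\eta_i^2$ and $\|\ell_i-\ell_0\|\leq C\eta_i^6$. Moreover, there is a linear functional $\rho_i$ on $\Num(X)$, of norm at most $n^{-3}$, such that every effective divisor $D$ on $X$ satisfies
\[\bigl(|\ip{\xi_i-\ell_i}D|-\eta_i\ip{\ell_i}D\bigr)_+\leq\rho_i(D).\]
\end{lem}

\begin{proof}
Delete the $e_i$ copies of $L_i$ from the product $A_1\cdots A_{n-2}$. What remains defines an $(e_i+2)$-linear form. After normalizing, apply Lemma \ref{mart} to it with $u=(1-t_i)L_{i-1}$, $w=t_ix_i$ and $\eta=\eta_i$. Replacing copies of $L_i$ by $u$ or $w$ gives another admissible sequence. So \ref{form} provides the hypotheses of that lemma, including the positivity condition for effective divisors.

Part (1) and \eqref{convex} give
\[\|\xi_i-\ell_i\|_{\ell_i}\leq\eta_i^2\|\ell_i\|_{\ell_i},\qquad\|\ell_{i-1}-\ell_i\|_{\ell_i}\leq C\eta_i^6\|\ell_i\|_{\ell_i}.\]
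By induction on $i$, we have $\|\ell_i\|_{\ell_i}=1+o(1)$, and the norms $\|\cdot\|_{\ell_i}$ and $\|\cdot\|$ agree up to a factor $1+o(1)$. This proves the first assertion. Part (2) gives a functional of norm at most $Cn\exp(-(\log n)^2/12)\leq n^{-3}$.
\end{proof}

\begin{parraf}\label{groups}
List the $2c+1$ classes $\ell_0,\dots,\ell_c,\xi_1,\dots,\xi_c$ as $(B_g)$. Give $\ell_i$ the multiplicity $m_g=e_i$ and $\xi_i$ the multiplicity $m_g=k_i+1$. Up to positive factors, this is the list $A_1,\dots,A_{n-2},x_1,\dots,x_c$. Put $n'=\sum m_g=n-2+c$. By Lemma \ref{estimates},
\begin{equation}\label{spread}
\sum_gm_g\|B_g-\ell_0\|^2\leq C\sum_{i\geq1}\bigl(e_i\eta_i^{12}+(k_i+1)\eta_i^4\bigr)=o(1).
\end{equation}
For $\zeta=(\zeta_g)\in\RR_{\geq0}^{2c+1}$ set
\[B(\zeta)=\sum m_g\zeta_g^2B_g,\qquad \Delta=\Bigl\{\zeta:\sum m_g\zeta_g<n'\Bigr\}.\]
\end{parraf}

\begin{propo}\label{class}
There are a $\QQ$-line bundle $Q$ on $X$ and a chain such that $\|Q-\sum m_gB_g\|=o(1)$ and $B(\zeta)-Q$ is ample on $\Sigma$ for every $\zeta\notin\Delta$.
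\end{propo}

\begin{proof}
Put $Q_0=\sum m_gB_g$ and let $\zeta\notin\Delta$. Let $\Gamma\neq0$ be an effective divisor on $X$ or an element of $\overline\CP$. The numbers $z_g=\ip{B_g}\Gamma$ are positive. We denote them also by $\lambda_i=\ip{\ell_i}\Gamma$ and $\mu_i=\ip{\xi_i}\Gamma$, and we put
\[E=\sum_{i=1}^c\bigl(|\mu_i-\lambda_i|-\eta_i\lambda_i\bigr)_+.\]
We claim that, for a constant $C_1$ depending only on $c$,
\begin{equation}\label{key}
\ip{B(\zeta)}\Gamma\geq\ip{Q_0}\Gamma-C_1\eta_c\lambda_0-C_1n^2E.
\end{equation}

Suppose first that $|\mu_i-\lambda_i|\leq2\eta_i\lambda_i$ for all $i$. Then \eqref{convex} gives $|\lambda_i-\lambda_0|\leq C\eta_i^5\lambda_0$ and $|\mu_i-\lambda_0|\leq C\eta_i\lambda_0$. From $\zeta_g^2z_g\geq2\zeta_g\lambda_0-\lambda_0^2/z_g$ and $\sum m_g\zeta_g\geq n'$ we get
\[\ip{B(\zeta)}\Gamma\geq\sum m_gz_g-\sum m_g\frac{(z_g-\lambda_0)^2}{z_g}.\]
The last sum is at most $C\lambda_0\sum_{i\geq1}(e_i\eta_i^{10}+(k_i+1)\eta_i^2)\leq C\eta_c\lambda_0$, as required.

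Suppose next that $|\mu_i-\lambda_i|>2\eta_i\lambda_i$ for some $i$. Then $\lambda_i\leq E/\eta_i\leq nE$. For every $j\geq1$ we have $\mu_j\leq2\lambda_j+E$. By \eqref{convex}, also $\lambda_{j-1}\leq2\lambda_j$ and $\lambda_j\leq2\lambda_{j-1}+E$. So all $z_g$ are at most $CnE$, and $\ip{Q_0}\Gamma\leq Cn^2E$. The right side of \eqref{key} is then negative for large $C_1$. This proves the claim.

Define $R\in\Num(X)$ by $\ip R\Gamma=C_1n^2\sum\rho_i(\Gamma)$. By Lemma \ref{estimates}, $\|R\|=o(1)$. Put
\[Q_1=Q_0-R-(C_1\eta_c+2\|R\|+1/n)\,\ell_0.\]
If $\Gamma$ is effective, then $E\leq\sum\rho_i(\Gamma)$, so $\ip{B(\zeta)-Q_1}\Gamma\geq0$ by \eqref{key}. If $\Gamma\in\overline\CP$, then $\|\Gamma\|\leq\sqrt2\lambda_0$, and Lemma \ref{estimates} gives $E=0$. In this case \eqref{key} gives $\ip{B(\zeta)-Q_1}\Gamma>0$. Since $\CP$ is self-dual, $B(\zeta)-Q_1\in\CP$.

Apply Proposition \ref{descend} to the compact set of classes $B(\zeta)-Q_1$ with $\sum m_g\zeta_g=n'$. They become nef on $\Sigma$. As the $B_g$ are ample on $\Sigma$, the same holds for all $\zeta\notin\Delta$. Finally, subtract from $Q_1$ a very small ample class of $X$ such that the difference $Q$ is rational.
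\end{proof}

\section{Line bundles on smooth thickenings}\label{sec5}

The following vanishing statement is obtained by restriction to complete intersections, as in K\"uronya's work \cite{Ku}.

\begin{lem}\label{vanish}
Under the hypotheses of \ref{setup}, $H^i(X,S^mN^\vee\otimes(\det N)^{-l})=0$ for $i\leq2$ and $(m,l)\in\NN^2\setminus\{0\}$. Consequently, every line bundle on $X$ extends to every smooth thickening with normal bundle $N$.
\end{lem}

\begin{proof}
The bundle is filtered by line bundles $-\sum_{i\geq1}\alpha_ix_i$ with $0\neq\alpha\in\NN^c$. All the $x_i$ and $A_j$ are ample on the threefold $X_{n-3}$ of a chain. The vanishing follows from \eqref{upper} and Kodaira's theorem on that threefold. The obstructions to extending a line bundle lie in the groups $H^2(X,S^mN^\vee)$ with $m\geq1$.
\end{proof}

\begin{thm}\label{growth}
Under the hypotheses of \ref{setup}, let $\FX$ be a smooth thickening of $X$ with normal bundle $N$. There are a line bundle $\CL$ on $\FX$ and $\epsilon>0$ such that, for all large $k$:
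\begin{enumerate}
\item $\dim H^0(\FX,\CL^k)\geq\epsilon k^{n+c}$;
\item a nonzero section of $\CL^k$ vanishes to order at most $k/\epsilon$ at each closed point.
\end{enumerate}
\end{thm}

\begin{proof}
Take $Q$ and the chain from Proposition \ref{class}. By Lemma \ref{vanish}, an integral multiple of $Q$ extends to a line bundle on $\FX$. It is enough to prove (1) and (2) for its powers, which we denote by $\CL_k$, where $\CL_k|_X=kQ$. In this proof, constants implied by $O(\cdot)$ may depend on all the data, but not on $k$.

For $s\in\NN^{n-2}$ and $\alpha\in\NN^c$, group terms as in \ref{groups} to write
\[\sum s_ja_jA_j+\sum\alpha_ix_i=kB(\zeta).\]
If $\zeta\notin\Delta$, the line bundle $k(Q-B(\zeta))$ is anti-ample on $\Sigma$, so it has $h^0=h^1=0$. Since $\Delta$ is bounded, \eqref{upper} shows that $kQ-\sum\alpha_ix_i$ has $h^0=h^1=0$ on $X$ unless $|\alpha|=O(k)$.

These line bundles are the graded pieces of a refinement of the $\CI$-adic filtration of $\CL_k$. The leading term of a nonzero section of $\CL_k$ is thus a nonzero section of $kQ-\sum\alpha_ix_i$ with $|\alpha|=O(k)$. Its multiplicity at a point is bounded by its degree in a projective embedding of $X$, which is $O(k)$. This proves (2).

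The same vanishing shows that $H^0(\FX,\CL_k)=H^0(\CL_k/\CI^m\CL_k)$ for $m\gg0$. By \ref{restr},
\begin{equation}\label{sum}
h^0(\FX,\CL_k)\geq\sum_{(s,\alpha):\ \zeta\in\Delta}\chi_1\bigl(\Sigma,k(Q-B(\zeta))\bigr).
\end{equation}

We estimate the terms. If $\Gamma\subset\Sigma$ is a smooth curve in a very ample multiple of $x_0$, every line bundle $G$ on $\Sigma$ satisfies $h^0(G)\leq\sum_{s\geq0}(G\cdot\Gamma-s\Gamma^2+1)_+$. Apply this to $h^2(kM)=h^0(K_\Sigma-kM)$, and use Riemann--Roch and $\chi_1=\chi-h^2$. Uniformly for $M$ in a bounded set, we get
\[\chi_1(\Sigma,kM)\geq\tfrac12\kappa k^2\Phi(M)-O(k),\qquad \Phi(M)=\ip M{\ell_0}_+^2-\|M-\ip M{\ell_0}\ell_0\|^2,\]
where $\kappa=\prod a_j$.

So \eqref{sum} is bounded below by a Riemann sum in the $n'$ variables $(s,\alpha)/k$. Each number $m_g\zeta_g^2$ is a positive linear combination of its own group of $m_g$ variables. The image of Lebesgue measure is therefore proportional to $\prod\zeta_g^{2m_g-1}d\zeta$. Normalize this to a probability measure on $\Delta$. Since $n'+2=n+c$, assertion (1) follows once we prove
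\begin{equation}\label{positive}
\EE\,\Phi(Q-B(\zeta))>0.
\end{equation}

Write $Q-B(\zeta)=\sigma\ell_0+W$, where
\[\sigma=n'-\sum m_g\zeta_g^2,\qquad W=\Bigl(Q-\sum m_gB_g\Bigr)+\sum m_g(1-\zeta_g^2)(B_g-\ell_0).\]
Then $\Phi(Q-B(\zeta))\geq\frac12\sigma_+^2-2\|W\|^2$. The variables $m_g\zeta_g/n'$ follow a Dirichlet law, and its moments are
\[\EE\zeta_g^j=\Bigl(\frac{n'}{m_g}\Bigr)^j\prod_{i=0}^{j-1}\frac{2m_g+i}{2n'+1+i}.\]
Hence $\EE(1-\zeta_g^2)^2\leq C/m_g$. By \eqref{spread} and Proposition \ref{class}, $\EE\|W\|^2=o(1)$.

It remains to bound $\EE\sigma_+^2$ from below. Write $\zeta=\varrho\zeta'$ with $\sum m_g\zeta'_g=n'$. The variables $\varrho$ and $\zeta'$ are independent, and $\Pr(\varrho\leq x)=x^{2n'}$ for $x\in[0,1]$. Each $\zeta'_g$ has mean $1$ and variance at most $1/(2m_g)$. By Markov's inequality, with probability at least $1/2$,
\[\sum m_g\zeta_g'^2=n'+\sum m_g(\zeta'_g-1)^2\leq n'+2c+1.\]
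If in addition $\varrho\leq1-(2c+2)/n'$, then $\sigma\geq1$. Thus $\EE\sigma_+^2\geq\frac13\exp(-4c-4)$ for large $n$, and \eqref{positive} follows.
\end{proof}

\section{Existence theorems for formal rational functions}\label{sec6}

We pass from sections to functions by counting values of a valuation, as in the theory of Newton--Okounkov bodies \cite{KK}.

\begin{propo}\label{functions}
Let $\FY$ be a smooth thickening of codimension $c$ of a smooth projective variety of dimension $d$. Let $p\colon\FX\to\FY$ be a fiber product, possibly empty, of full flag bundles of vector bundles on $\FY$. Suppose that a line bundle $\CL$ on $\FX$ satisfies \emph{(1)} and \emph{(2)} of Theorem \ref{growth}. Then $K(\FY)$ contains functions $f_1,\dots,f_{d+c}$ with $df_1\wedge\dots\wedge df_{d+c}\neq0$. In particular they are algebraically independent.
\end{propo}

\begin{proof}
Let $e$ be the relative dimension of $p$, so that $n=d+e$. Identify the completed local ring at a closed point of $\FX$ with $\CC[[t_1,\dots,t_{n+c}]]$, and trivialize $\CL$ there. Both $K(\FY)$ and $W_k=H^0(\FX,\CL^k)$ embed in the fraction field of this ring. Order monomials by degree and then lexicographically, and let $\nu$ be the valuation given by the exponent of the least monomial. The set $\nu(W_k\setminus0)\subset\ZZ^{n+c}$ has $\dim W_k$ elements, and by (2) they have size $O(k)$.

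The sheaf $p_*\CL^k$ is locally free of rank $O(k^e)$. Choose a maximal family of its global sections with nonzero exterior product. By Cramer's rule, every global section is a combination of these with coefficients in $K(\FY)$. So $W_k$ spans a $K(\FY)$-vector space of dimension $O(k^e)$.

Elements whose values lie in distinct cosets of $\nu(K(\FY)^\times)$ are linearly independent over $K(\FY)$. If this group has rank $r$, each coset has $O(k^r)$ points of size $O(k)$. Hence $\dim W_k=O(k^{e+r})$, and (1) gives $r\geq d+c$.

Choose $f_1,\dots,f_{d+c}\in K(\FY)$ with linearly independent values. The entries $t_j\partial_jf_i/f_i$ lie in the valuation ring, and their residues form the matrix with rows $\nu(f_i)$. This matrix has rank $d+c$, so the differentials $df_i$ are independent.
\end{proof}

Taking $p$ to be the identity, we obtain a first result, in which the normal bundle is only partially ample.

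\begin{cor}
Under the hypotheses of \ref{setup}, every smooth thickening $\FX$ of $X$ with normal bundle $N$ has $\dim\FX$ algebraically independent formal rational functions.\qed
\end{cor}

\begin{lem}\label{pullback}
Let $p\colon X\to Y$ be a morphism of projective varieties whose fibers have dimension at most $e$. Let $N$ be an ample bundle on $Y$ and $x_0$ a very ample line bundle on $X$. Then $p^*N$ is ample on the common zero set of some $e$ sections of positive multiples of $x_0$.
\end{lem}

\begin{proof}
This is clear for $e=0$. Otherwise let $M$ be the pull-back of an ample line bundle of $Y$. A subvariety $B\subset X$ of dimension $e+j$ has image of dimension at least $j$, so $M^jx_0^eB>0$. By Theorem \ref{nakai}, $M$ is ample on such a zero set. That set is then finite over $Y$, so $p^*N$ is ample on it.
\end{proof}

\begin{thm}\label{main}
For every $c\geq1$ there is an integer $d_0(c)$ with the following property. Let $Y$ be a smooth projective variety of dimension $d\geq d_0(c)$, and let $\FY$ be a smooth thickening of $Y$ of codimension $c$ with ample normal bundle $N$. Suppose that $N$ has a filtration by subbundles such that each quotient is a line bundle or the restriction of a vector bundle on $\FY$.

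Then $K(\FY)$ is a finitely generated field of transcendence degree $d+c$, and it contains $d+c$ functions with linearly independent differentials.
\end{thm}

\begin{proof}
Extend the quotients of rank at least two to $\FY$. Let $p\colon\FX\to\FY$ be the fiber product of their full flag bundles. Its relative dimension $e$ is at most $c(c-1)/2$. The formal scheme $\FX$ is a smooth thickening of a smooth projective variety $X$ of dimension $n=d+e$. Its normal bundle is $p^*N$, which is filtered by line bundles. By Lemma \ref{pullback}, the hypotheses of \ref{setup} hold once $d$ is large in terms of $c$.

Theorem \ref{growth} and Proposition \ref{functions} provide the $d+c$ functions. Hartshorne's theorem, recalled in \ref{thick}, gives the upper bound and finite generation.
\end{proof}

\begin{cor}
Let $\FY$ be a smooth thickening of $Y$ of codimension $c$ with ample normal bundle $N$, and let $\dim Y\geq d_0(c)$. The conclusion of Theorem \ref{main} holds in each of the following cases:
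\begin{enumerate}
\item $Y$ is the zero scheme of a section of a vector bundle of rank $c$ on $\FY$;
\item $N$ is an iterated extension of line bundles;
\item the inclusion $Y\hookrightarrow\FY$ has a retraction.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1) the given bundle extends $N$, and in case (3) so does the pull-back of $N$. Case (2) is part of the theorem.
\end{proof}

In codimension two the hypothesis on the filtration can be removed.

\begin{thm}\label{codimtwo}
There is an integer $d_0$ with the following property. Let $Y$ be a smooth projective variety of dimension $d\geq d_0$, and let $\FY$ be any smooth thickening of $Y$ of codimension two with ample normal bundle. Then $K(\FY)$ is a finitely generated field of transcendence degree $d+2$, and it contains $d+2$ functions with linearly independent differentials.
\end{thm}

\begin{proof}
We extend the normal bundle $N$ by Serre's construction. Let $p\colon X=\PP(N)\to Y$. By Lemma \ref{pullback}, the pair $(X,p^*N)$ satisfies \ref{setup}. Lemma \ref{vanish} and the projection formula give
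\[H^i(Y,S^mN^\vee\otimes(\det N)^{-l})=0\qquad\text{for }i\leq2,\ (m,l)\in\NN^2\setminus\{0\}.\]
The case $l=0$ shows that $(\det N)^{-1}$ extends to a line bundle $\mathcal D$ on $\FY$. Let $\CI$ be the ideal of $Y$. The case $l=1$ shows that $H^1$ and $H^2$ vanish for all the sheaves $\mathcal D/\CI^m\mathcal D$. Passing to the limit, $H^2(\FY,\mathcal D)=0$.

The Koszul resolution gives $\mathcal Hom(\CI,\mathcal D)=\mathcal D$ and $\mathcal Ext^1(\CI,\mathcal D)=\det N\otimes\mathcal D|_Y=\CO_Y$. So there is an exact sequence
\[\operatorname{Ext}^1(\CI,\mathcal D)\longrightarrow H^0(Y,\CO_Y)\longrightarrow H^2(\FY,\mathcal D)=0.\]
A lift of $1$ defines an extension $0\to\mathcal D\to\mathcal E\to\CI\to0$ that is locally the Koszul resolution. Thus $\mathcal E$ is locally free of rank two, and the surjection $\mathcal E|_Y\to\CI/\CI^2$ is an isomorphism. Hence $\mathcal E^\vee$ extends $N$, and Theorem \ref{main} applies.
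\end{proof}

\begin{rem}
The constants $d_0$ given by this proof are very large, whereas \cite[Question 1.1]{FLP} proposes the threshold $d>c$. For $c\geq3$, the hypothesis on the filtration serves only to extend a bundle of flags of $N$ over $\FY$. We do not know whether it can be dropped.
\end{rem}

\begin{thebibliography}{ALOV}

\bibitem[AJP]{AJP} L. Alonso Tarr\'{\i}o, A. Jerem\'{\i}as L\'opez, M. P\'erez Rodr\'{\i}guez, \emph{Local structure theorems for smooth maps of formal schemes}, J. Pure Appl. Algebra \textbf{213} (2009).

\bibitem[ALOV]{ALOV} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, \emph{Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid}, Ann. of Math. \textbf{199} (2024).

\bibitem[CNX]{CNX} G. Chen, S. Nie, Y. Xu, \emph{A numerical criterion for complex Hessian type equations on projective manifolds}, arXiv:2608.03815.

\bibitem[De]{De} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985).

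\bibitem[Ev]{Ev} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995).

\bibitem[FLP]{FLP} M. Falla Luza, F. Loray, J. V. Pereira, \emph{Submanifolds with ample normal bundle}, arXiv:2303.12553.

\bibitem[Fa]{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991).

\bibitem[Gi]{Gi} D. Gieseker, \emph{On two theorems of Griffiths about embeddings with ample normal bundle}, Amer. J. Math. \textbf{99} (1977).

\bibitem[Gr]{Gr} P. Griffiths, \emph{The extension problem in complex analysis II: embeddings with positive normal bundle}, Amer. J. Math. \textbf{88} (1966).

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem[HM]{HM} H. Hironaka, H. Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968).

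\bibitem[KK]{KK} K. Kaveh, A. G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

\bibitem[Ku]{Ku} A. K\"uronya, \emph{Positivity on subvarieties and vanishing of higher cohomology}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Ma]{Ma} G. Marinescu, \emph{Asymptotic Morse inequalities for pseudoconcave manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{23} (1996).

\bibitem[RS]{RS} G. V. Ravindra, V. Srinivas, \emph{The Noether--Lefschetz theorem for the divisor class group}, J. Algebra \textbf{322} (2009).

\bibitem[Ro]{Ro} H. Rossi, \emph{Attaching analytic spaces to an analytic space along a pseudoconcave boundary}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965.

\bibitem[Vo]{Vo} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996).

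\end{thebibliography}

\end{document}
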